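\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\CC}{{\bf C}}
\newcommand{\RR}{{\bf R}}
\newcommand{\QQ}{{\bf Q}}
\newcommand{\ZZ}{{\bf Z}}
\newcommand{\Adeles}{{\bf A}}
\newcommand{\Qbar}{\overline{\QQ}}
\newcommand{\OO}{\mathcal O}
\newcommand{\pp}{\mathfrak p}
\newcommand{\mm}{\mathfrak m}
\newcommand{\lieg}{\mathfrak g}
\newcommand{\LL}{\mathscr L}
\newcommand{\XX}{\mathscr X}
\newcommand{\XB}{\overline{\mathscr X}}
\newcommand{\YY}{\mathscr Y}
\newcommand{\lA}{\mathsf A}
\newcommand{\lB}{\mathsf B}
\newcommand{\ft}{\mathbf t}
\newcommand{\half}{\tfrac12}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\res}{Res}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\vol}{vol}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
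\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\begin{document}

\title[$p$-adic Rankin-Selberg convolutions of arbitrary ranks]{Modular symbols for Eisenstein classes and $p$-adic Rankin-Selberg convolutions of arbitrary ranks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct bounded $p$-adic measures interpolating the twisted critical values of the Rankin-Selberg $L$-function of two ordinary cohomological cuspidal representations of $\GL_m$ and $\GL_n$ over a number field. The ranks are arbitrary, the infinity types need not interlace, no self-duality is assumed, and central values are included. Our conditions on the infinity types are empty in the interlacing case on $\GL_{n+1}\times\GL_n$. Over $\QQ$ they hold whenever $mn$ is even and the highest weights are regular. As an application we obtain $p$-adic $L$-functions for tensor products of symmetric powers of modular forms.
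\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

According to conjectures of Coates, Perrin-Riou and Panchishkin \cite{CPR,Pan}, the twisted critical values of an ordinary motivic $L$-function are the integrals of a bounded $p$-adic measure. Rankin-Selberg convolutions on $\GL_m\times\GL_n$ are a natural test of this prediction, since their complex theory is available for all $m$ and $n$. Their $p$-adic theory is far less complete, because the known constructions need an integral representation with a cohomological meaning.

Such an integral exists if $m=n+1$ and the infinity types interlace. Following \cite{Sch,KMS}, Januszewski \cite{Jan11} constructed the measure in this case over any number field, for constant coefficients. He later treated all interlacing weights \cite{Jan24}. The periods are non-zero by Sun \cite{Sun}, and Liu and Sun \cite{LS} determined the interpolation factors at all characters. Recently D.~Liu \cite{Liu} treated balanced weights for $m=n$ over fields containing a CM field. The other constructions known to us concern small ranks, as in \cite{Hida,LW}, or representations with a self-duality, as in \cite{DJR}. The extension to other pairs $(m,n)$ is raised in the introduction of \cite{Jan11}, and the extension to weights that do not interlace is stated as an open problem in \cite{Jan24}. In this paper we address both.

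To state the result, let $\pi$ and $\sigma$ be cohomological cuspidal representations of $\GL_m(\Adeles_k)$ and $\GL_n(\Adeles_k)$, where $k$ is a number field. At an embedding $\iota:k\to\CC$ their infinitesimal characters are lists of \emph{exponents}
$$
a_{\iota,1}>\dots>a_{\iota,m},\qquad b_{\iota,1}>\dots>b_{\iota,n}.
$$
Suppose that all $a_{\iota,i}+b_{\iota,j}$ lie in $\half+\ZZ$. Merge the $a_{\iota,i}$ and the $-b_{\iota,j}$ into one decreasing sequence, and write $\lA$ for the former and $\lB$ for the latter. This gives a word $W_\iota$. We call the pair $(\pi,\sigma)$ \emph{critical} if $W_{\bar\iota}$ is the reverse of $W_\iota$ for every $\iota$. Then $s=\half$ is critical in Deligne's sense, and the converse holds unless $k$ is totally real and $mn$ is odd. Other critical points, and twists by a fixed algebraic Hecke character, are absorbed into $\sigma$.

Let $S_p$ be a non-empty set of places above $p$. We consider three conditions.
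\begin{itemize}
\item[(H1)] $W_\iota=W_{\iota'}$ whenever $\iota$ and $\iota'$ induce the same place in $S_p$.
\item[(H2)] Two exponents which give adjacent equal letters of a word $W_\iota$ differ by at least $2$.
\item[(H3)] Those $W_\iota$ which are palindromes all have the same letter in the middle.
\end{itemize}
For ordinary representations (H1) is Panchishkin's condition. (H2) holds if the highest weights are regular. (H3) is automatic unless $m$ and $n$ are both even. Both (H1) and (H3) hold if $W_\iota$ is independent of $\iota$, for instance if $k=\QQ$. In the situation of \cite{Jan11,Jan24,LS} every word is $\lA\lB\lA\cdots\lB\lA$, and all three conditions are empty.

Suppose that $\pi$ and $\sigma$ are ordinary at each $\pp\in S_p$, with inducing characters $\nu_{\pp,i}$ and $\nu'_{\pp,j}$ numbered as in \eqref{eq:ord} below. Put
\begin{equation}\label{eq:L}
\LL(\chi;\pi,\sigma):=
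\prod_{\pp\in S_p}\ \prod_{a_{\iota,i}+b_{\iota,j}>0}
\gamma(\half,\nu_{\pp,i}\nu'_{\pp,j}\chi_\pp,\psi_\pp)^{-1}\cdot
L^{S_p}(\half,(\pi\otimes\chi)\times\sigma).
\end{equation}
The inner product is over pairs $(i,j)$, for any one $\iota$ inducing $\pp$, and $L^{S_p}$ omits the factors at $S_p$ and at infinity. This is the modification at $p$ predicted by Coates and Perrin-Riou. Assume (H1)--(H3), and if $m=n$ let $S_p$ contain all places above $p$. Our main result, Theorem \ref{thm:main}, gives a period $\Omega\in\CC^\times$ and a $p$-adically bounded $\Qbar$-valued measure $\mu$ with
$$
\Omega\cdot\int\chi\,d\mu=\LL(\chi;\pi,\sigma)
$$
for \emph{every} Hecke character $\chi$ of finite order which is unramified outside $S_p$ and trivial at infinity.

The proof starts by adding Hecke characters and dihedral forms to $\pi$ and $\sigma$ until the weights interlace on some $\GL_{N+1}\times\GL_N$. The use of Eisenstein series in this integral goes back to Mahnkopf \cite{Mah}. Auxiliary summands were used for algebraicity questions by Grobner and Sachdeva \cite{GS} and, for general relative positions, by Chen \cite{Chen}. Two problems then arise.

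First, both representations are now Eisenstein, so the modular symbol diverges. Ichino and Yamana \cite{IY} regularize such periods analytically, but we need an integral structure. We choose vectors at auxiliary places whose constant terms vanish on the part of the boundary met by the cycles (Proposition \ref{prop:null}). They define relative cohomology classes, and these give a measure for a product of four $L$-functions.

Second, one factor must be extracted from this product. Division is not available, because the other three factors are not known to be measures, and it would in any case introduce poles. We let the auxiliary forms vary over all their twists and prove a factorization theorem: if $B$ has no zeros and $\chi\mapsto A(\chi)B(\chi\eta)$ is given by a measure for each $\eta$, then so is $A$ (Theorem \ref{thm:factor}). No uniformity in $\eta$ is required, so the denominators of the Eisenstein classes play no role.

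The result falls short of the full conjecture. We obtain one measure for each critical point and do not compare these measures, nor do we compare $\Omega$ with Deligne's period. The case of totally real $k$ and odd $mn$ is not covered, and we cannot remove (H2) or (H3). Without (H2) some auxiliary $L$-values are forced to be central, and we do not know that they are non-zero.

\section*{Notation}

We write $\Adeles$ for the ad\`eles of $\QQ$ and fix a non-trivial character $\psi$ of $k\backslash\Adeles_k$. At a finite place $v$ we have a uniformizer $\varpi_v$ and the residue cardinality $q_v$. Normalized parabolic induction is denoted by $\times$ or $\Ind$. We fix an isomorphism $\CC\cong\CC_p$ and so obtain $|\cdot|_p$ and $v_p$ on $\CC$. The main theorem depends only on their restrictions to $\Qbar$. We write $\iota\mid\pp$ if $\iota$ induces $\pp$.

Let $\Theta$ be the Galois group of the maximal abelian extension of $k$ unramified outside $S_p$ and split at infinity, viewed as a quotient of $\Adeles_k^\times$. Then $\Theta\cong\Delta\times\ZZ_p^\delta$ with $\Delta$ finite. Let $\widehat\Theta$ be its group of characters of finite order. A \emph{measure} is a $|\cdot|_p$-bounded distribution on $\Theta$. We call a function $A:\widehat\Theta\to\CC$ \emph{interpolable} if $A(\chi)=\Omega\int\chi\,d\mu$ for some $\Omega\in\CC^\times$ and some $\Qbar$-valued measure $\mu$.

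We call a cuspidal $\pi$ \emph{cohomological} if $\pi\otimes|\cdot|^y$ is regular algebraic for some $y\in\half\ZZ$. Its exponents then lie in a single coset of $\ZZ$ in $\half\ZZ$. By \cite[Th\'eor\`eme 3.13, Lemme 4.9]{Clo} its finite part is defined over $\Qbar$, and its archimedean parameters restrict on $\CC^\times$ to
$$
\bigoplus_i z^{a_{\iota,i}}\bar z^{a_{\bar\iota,m+1-i}},\qquad a_{\iota,i}+a_{\bar\iota,m+1-i}=w(\pi).
$$
Here $w(\pi)$ is the integer for which $\pi\otimes|\cdot|^{-w(\pi)/2}$ is unitary. Let $k_1$ be the largest totally real or CM subfield of $k$. Purity for all conjugates of $\pi$ shows that $a_{\iota,i}$ depends only on $\iota|_{k_1}$, cf.\ \cite[\S2.4]{Pat}.

We call $\pi$ \emph{ordinary} at $\pp$ if $\pi_\pp$ is a subquotient of a principal series $\nu_{\pp,1}\times\dots\times\nu_{\pp,m}$ with
\begin{equation}\label{eq:ord}
v_p(\nu_{\pp,i}(p))=-\sum_{\iota\mid\pp}a_{\iota,i}.
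\end{equation}
The characters may be ramified, so this is often called near ordinarity. For unramified $\pi_\pp$ and constant coefficients it is the condition of \cite{Jan11}. For $m=1$ it always holds.

Let $(\pi,\sigma)$ be critical. Then the archimedean $L$-factor has no pole at $\half$. Moreover
\begin{equation}\label{eq:notdual}
\sigma^\vee\not\cong\pi\otimes\chi|\cdot|^s\qquad\text{for all $\chi$ of finite order and all $s$,}
\end{equation}
since otherwise all $W_\iota$ would begin with one letter and end with the other. So the $L$-function in \eqref{eq:L} is entire. The inverse $\gamma$-factors in \eqref{eq:L} are finite, because \eqref{eq:ord} excludes $\nu_{\pp,i}\nu'_{\pp,j}\chi_\pp=|\cdot|^{-1/2}$ for the pairs $(i,j)$ that occur.

\section{Modular symbols for non-cuspidal classes}

Fix $N\ge1$. Let $G=\res_{k/\QQ}(\GL_{N+1}\times\GL_N)$, and embed $H=\res_{k/\QQ}\GL_N$ by $h\mapsto(\diag(h,1),h)$. We write $G_v,H_v,\dots$ for the local groups at a place $v$ of $k$, and $G_T,H_T,\dots$ for their products over a set $T$. Let $K_\infty\subseteq G(\RR)$ be the standard maximal compact subgroup, $A_G\cong\RR_{>0}^2$ the split component of the center, and $C=K_\infty^0A_G$. For compact open subgroups $K\subseteq G(\Adeles^{\rm f})$ and $K'\subseteq K\cap H(\Adeles^{\rm f})$ put
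$$
\XX_K=G(\QQ)\backslash G(\Adeles)/CK,\qquad
\YY_{K'}=H(\QQ)\backslash H(\Adeles)/(C\cap H(\RR))K'.
$$
We always take $K$ so small that the arithmetic groups involved are torsion free. The group $C\cap H(\RR)$ is compact and connected, so $\YY_{K'}$ is an oriented manifold. Let $d$ be its dimension and $j:\YY_{K'}\to\XX_K$ the natural map. Let $\XB_K$ be the Borel-Serre compactification \cite{BS}, with faces $e(Q)$.

For $1\le i\le N$ let $P_i^+$ and $P_i^-$ be the parabolic subgroups of $G$ attached to the cocharacters $\diag(x{\bf1}_i,{\bf1}_{N-i})$ and $\diag({\bf1}_{N-i},x^{-1}{\bf1}_i)$ of $H$. We call them \emph{extremal}. Fix a finite set $T$ of finite places. For extremal $P$ let $Z_P\subseteq\XB_K$ be the image of
$$
\overline{e(P)}\times\{g\in G(\Adeles^{\rm f})\mid g_T\in P_TH_T\},
$$
and let $Z$ be the union of the $Z_P$. This is a union of closed faces.

\begin{definition}
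An automorphic form $\phi$ on $G(\Adeles)$ is \emph{null} if, for each extremal $P$, its constant term $\phi_P$ vanishes at all $g\in G(\Adeles)$ with $g_T\in P_TH_T$.
\end{definition}

Let $V$ be a complex algebraic representation of $G$ and $\kappa:V\to\CC$ an $H$-invariant functional. The following is a relative form of Borel's results on forms with growth conditions \cite{Bor}.

\begin{proposition}\label{prop:symbol}\leavevmode
\begin{itemize}
\item[(i)] A closed subset of $\XB_K$ disjoint from $Z$ has compact preimage in $\YY_{K'}$. Hence for any local system there is a pullback $j^*:H^d(\XB_K,Z)\to H^d_{\rm c}(\YY_{K'})$.
\item[(ii)] A null form is rapidly decreasing on $H(\QQ)\backslash H(\Adeles)$.
\item[(iii)] Let $\omega$ be a closed $V$-valued $d$-form on $\XX_K$ whose coefficients are null automorphic forms. Its class has a canonical lift $[\omega]\in H^d(\XB_K,Z;V)$, compatible with translations and changes of level outside $T$. For each connected component $\mathcal C$ of $\YY_{K'}$,
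$$
\int_{\mathcal C}\kappa(j^*\omega)=\langle\kappa j^*[\omega],[\mathcal C]\rangle.
$$
\end{itemize}
\end{proposition}

\begin{proof}
A point $y$ of a face $e(Q)$ has a neighborhood of the form $[0,\epsilon)^l\times\text{ball}$. The corner coordinates $t_1,\dots,t_l$ are the inverses of the simple roots of $Q$. Put $t=t_1\cdots t_l$. If $y\in Z_P$, then near $y$ the set $Z_P$ is defined by the vanishing of one or two of the $t_i$. Let $t_P$ be their maximum.

We claim that any sequence tending to infinity in $\YY_{K'}$, represented in a Siegel set, has a subsequence which converges to a point of some $Z_P$ and along which
\begin{equation}\label{eq:approach}
t_P(h)\ll\|h\|^{-c},\qquad t(h)\gg\|h\|^{-1/c}
\end{equation}
for some $c>0$. Let $\diag(x_1,\dots,x_N)$ be the split component of $h$. The ratios $x_i/x_{i+1}$ are bounded below. Insert the number $1$ after the last $x_i\ge1$, or in front if there is none. The $N$ consecutive ratios of the new sequence are again bounded below. On a subsequence the place of insertion is constant, so that $h$ stays in one Siegel set of $G$. We may also assume that $h$ converges in $\XB_K$ and that the largest ratio $\varrho$ occurs at a fixed place. This $\varrho$ is bounded above and below by positive powers of $\|h\|$, up to constants.

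Cut the sequence at $\varrho$. If the part not containing the inserted $1$ consists of the first $i$ entries, take $P=P_i^+$. If it consists of the last $i$ entries, take $P=P_i^-$. The simple root defining $P$ in $\GL_{N+1}$ has the value $\varrho$. The one in $\GL_N$, present if $i<N$, has a value $\gg\varrho$. This proves the claim, and (i) follows.

Call a smooth $V$-valued form on the interior \emph{tempered} near $y$ if each partial derivative of its coefficients, in the above coordinates and a horizontal frame of $V$, is $O(t^{-a})$ for some $a$. Call it \emph{small} if in addition, for each $P$ with $y\in Z_P$, each derivative is $O(t_P^bt^{-a})$ for some $a$ and all $b$. The invariant frames and the coordinate frames differ by tempered matrices. So the approximation of an automorphic form by its constant terms \cite[I.2.10]{MW95}, applied in both factors of $G$, shows that forms with null automorphic coefficients are small. By \eqref{eq:approach}, small forms pull back to rapidly decreasing forms on $\YY_{K'}$. The same estimates prove (ii).

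Small forms give a complex of fine sheaves on $\XB_K$. At $y\notin Z$ the Poincar\'e homotopy for the linear contraction to an interior point preserves temperedness. So the stalk resolves $V$. At $y\in Z_P$ we use instead the maps which multiply the coordinates defining $Z_P$ by $u\in(0,1]$. They multiply $t_P$ by $u$ and $t$ by at least $u^2$, and they increase no $t_{P'}$. Taking the geometric mean of the bounds for $P$ and $P'$, we see that the derivatives of the pullback of a small form are $O(u^{b-2a}(t_Pt_{P'})^bt^{-a})$ for all $b$. Thus the homotopy integral over $u$ converges to a small form, with no boundary term at $u=0$. The stalk is therefore acyclic.

Hence small forms compute $H^\bullet(\XB_K,Z;V)$, and this defines $[\omega]$. The tempered forms vanishing near $Z$ give a fine subcomplex with the same cohomology sheaves. So $\omega=\omega_0+d\beta$, where $\beta$ is small and $\omega_0$ vanishes near $Z$. The compactly supported form $j^*\omega_0$ represents $j^*[\omega]$. Finally $j^*\beta$ and its differential are rapidly decreasing on the complete manifold $\mathcal C$, so $\int_{\mathcal C}d\kappa(j^*\beta)=0$ by Stokes' theorem.
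\end{proof}

\section{A local Birch lemma and null vectors}

\begin{definition}
An \emph{interlacing datum} consists of cohomological cuspidal representations $\pi_1,\dots,\pi_r$ and $\sigma_1,\dots,\sigma_{r'}$ of total ranks $N+1$ and $N$, all ordinary at $S_p$, and a finite set $S$ of finite places containing the ramified places and those above $p$. We require the following.
\begin{itemize}
\item[(D1)] The exponents of the $\pi_i$ lie in $\frac N2+\ZZ$. Each pair $(\pi_i,\sigma_j)$ is critical and satisfies (H1). At each $\iota$ the exponents of all $\pi_i$ and all $\sigma_j^\vee$ are distinct and together form the word $\lA\lB\lA\cdots\lB\lA$.
\item[(D2)] No two of the $\pi_i$, and no two of the $\sigma_j$, differ by a twist by $|\cdot|^s$.
\item[(D3)] $\Pi=\pi_1\times\dots\times\pi_r$ and $\Sigma=\sigma_1\times\dots\times\sigma_{r'}$ are irreducible at each $v\in S$.
\end{itemize}
\end{definition}

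Fix such a datum until the end of Section \ref{sec:bounded}, and number both families by decreasing $w$. Put $I=\Pi\boxtimes\Sigma$ and
$$
\LL(\chi;\Pi,\Sigma):=\prod_{i,j}\LL(\chi;\pi_i,\sigma_j).
$$
For a local vector $f$ with $(\psi,\psi^{-1})$-Whittaker function $W_f$ we have the zeta integral
$$
\Psi(s,f,\chi)=\int_{U_N(k_v)\backslash H_v}W_f(h)\,\chi(\det h)\,|\det h|^{s-\frac12}\,dh,
$$
where $U_N$ is the upper unipotent group. At finite places we use Haar measures with rational volumes. For $v\in S$ the irreducible generic representation $I_v$ has a model over $\Qbar$. By uniqueness of the Whittaker functional, the $f$ with $\Qbar$-valued $W_f$ form such a model. We call these vectors \emph{rational}.

Any two exponents of $\Pi$ are separated by one of $\Sigma^\vee$, and conversely. Therefore (D1) implies that the order in which the exponents of the various $\pi_i$ follow each other is reversed by $\iota\mapsto\bar\iota$, and that it is the same for all $\iota$ above a given $\pp\in S_p$. The same holds for $\Sigma$.

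\subsection*{The archimedean places}
By the first of these properties, each archimedean parameter of $\Pi$ or $\Sigma$ restricts to $\bigoplus z^{x_i}\bar z^{y_i}$ with $x_i$ decreasing and $y_i$ increasing. The standard module of such a parameter is irreducible, generic and cohomological; these are the representations studied in \cite{JLS}. They need not be essentially tempered. Let $V$ be the irreducible algebraic representation whose dual has the infinitesimal character of $I_\infty$. By interlacing and the branching law there is an $H$-invariant functional $\kappa\neq0$ on $V$. We take it to be defined over a number field.

We use two results of Jin, Liu and Sun \cite[\S1.1 and Theorem 1.6(b)]{JLS}, combined over the archimedean places by the K\"unneth formula.
\begin{itemize}
\item[(A1)] $H^q(\lieg,C;I_\infty\otimes V)=0$ for $q<d$. In degree $d$ each character of $K_\infty/K_\infty^0$ occurs at most once.
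\item[(A2)] There is a $d$-cocycle $\eta_\infty$, whose class is an eigenvector of $K_\infty/K_\infty^0$, with the following property. Evaluate $\eta_\infty$ on a basis of the tangent space of $H(\RR)/(C\cap H(\RR))$ and apply $\kappa$. The resulting vector $f_\infty\in I_\infty$ satisfies $\Psi(\half,f_\infty,1)\neq0$.
\end{itemize}

\subsection*{The places in $S_p$}
By the second property, the inducing characters of the $\pi_i$ at $\pp$ merge into a list $\nu_{\pp,1},\dots,\nu_{\pp,N+1}$ which satisfies \eqref{eq:ord} for the merged exponents. Likewise we get $\nu'_{\pp,1},\dots,\nu'_{\pp,N}$. By interlacing, the $\gamma$-factors in $\LL(\chi;\Pi,\Sigma)$ are those with $i+j\le N+1$.

Let $B^-\subseteq G$ be the lower triangular Borel subgroup and $U$ the upper unipotent subgroup. Let $\mathcal I$ be the normalized induction of these characters from $B^-_{S_p}$ to $G_{S_p}$. Its elements satisfy $f(bg)=\theta(b)f(g)$ for a $\Qbar$-valued character $\theta$. If $\lambda$ is the highest weight of $V^\vee$, then \eqref{eq:ord} says that
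\begin{equation}\label{eq:unit}
|\theta(b)\lambda(b)|_p=1\qquad\text{for diagonal }b\in G_{S_p}.
\end{equation}
For $i>j$ we have $v_p(\nu_{\pp,i}(p)/\nu_{\pp,j}(p))>0$, so $\nu_{\pp,i}\neq\nu_{\pp,j}|\cdot|$. The same holds for $\nu'$. By \cite[Theorems 6.1 and 9.7]{Zel} the contragredient of $\mathcal I$ then has a unique irreducible submodule, and it is generic. So there is a surjection $\mathcal I\to I_{S_p}$. We scale it so that $\Qbar$-valued functions go to rational vectors, and we omit it from the notation.

We use the following theorem of Li, Liu, Su and Sun \cite[Lemma 1.1, Theorem 1.6(b)]{LLSS}, which serves the same purpose in \cite{LS}. There is $z\in\GL_{N+1}(\ZZ)\times\GL_N(\ZZ)$ such that $(b,h)\mapsto bzh$ is an open embedding $B_\pp^-\times H_\pp\to G_\pp$. For suitably normalized measures and Jacquet integrals,
\begin{equation}\label{eq:llss}
\int_{H_\pp}f(zh)|\det h|^{s-\frac12}dh=
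\prod_{\substack{j<i\\ i+j\le N+1}}(\nu_i\nu_j')(-1)\prod_{i+j\le N+1}\gamma(s,\nu_i\nu'_j,\psi_\pp)\cdot\Psi(s,f,1).
\end{equation}
This holds on any principal series, for $s$ and the real parts of the characters in a certain non-empty open set. A function with compact support in the open orbit extends to a holomorphic family under unramified twists. For such $f$ the identity therefore holds for all parameters, by analytic continuation.

Let $K_0\subseteq G_{S_p}$ be a principal congruence subgroup of level $p^c$, $c\ge2$, such that $\theta$ is trivial on $B_0=B^-\cap K_0$. Put $U_0=U\cap K_0$ and
$$
t_p=(\diag(p^N,\dots,p,1),\diag(p^{N-1},\dots,p,1))\in G_{S_p}.
$$
Let $\varphi\in\mathcal I$ be supported on $B^-K_0$ and equal to $1$ on $K_0$. For $e\geq1$ define
$$
f_e=\theta(t_p)^{-e}z^{-1}t_p^e\cdot\varphi,\qquad
K_e=K_0\cap t_p^eK_0t_p^{-e},\qquad K'_e=H_{S_p}\cap z^{-1}K_ez.
$$

\begin{proposition}[local Birch lemma]\label{prop:local}
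The groups $K_e'$ shrink to $1$. For all large $e$ and all $\chi\in\widehat\Theta$ trivial on $\det K'_e$,
$$
\Psi(s,f_e,\chi)=c_p\vol(K_e')\prod_{\pp\in S_p}\prod_{i+j\le N+1}\gamma(s,\nu_{\pp,i}\nu'_{\pp,j}\chi_\pp,\psi_\pp)^{-1},
$$
where $c_p\ne0$ is independent of $s$, $e$ and $\chi$.
\end{proposition}

\begin{proof}
We have $K_e=B_0U_e$ with $U_e=t_p^eU_0t_p^{-e}$. The function $f_e$ is supported on $B^-U_ez$ and equals $1$ on $K_ez$. The groups $U_e$ shrink to $1$. So for large $e$ each $u\in U_e$ is uniquely of the form $b\cdot zhz^{-1}$, and here $b\in B_0$ and $h$ is close to $1$. It follows that $zh\in B^-U_ez$ if and only if $h\in K'_e$, and that $K_e'$ shrinks to $1$. Thus $h\mapsto f_e(zh)$ is the characteristic function of $K_e'$.

Now apply \eqref{eq:llss} with $\nu'\chi_\pp$ in place of $\nu'$. The signs that depend on $\chi$ are powers of $\prod_{\pp\in S_p}\chi_\pp(-1)=1$.
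\end{proof}

\subsection*{The auxiliary places}
Let $v\in S\setminus S_p$. For $x\in\CC^\times$ let $\lambda_x$ be the unramified character with $\lambda_x(\varpi_v)=x$. By \cite[Theorem 2.7]{JPSS} there is a surjection $\Psi^\natural:I_v\to\CC[X^{\pm1}]$ with
$$
\Psi(s,f,\lambda_x)=L(s,(\Pi_v\otimes\lambda_x)\times\Sigma_v)\cdot\Psi^\natural(f)(xq_v^{1/2-s}).
$$
By (D3) this $L$-factor is the product of those of the pairs $(\pi_i,\sigma_j)$.

A \emph{face type} is a triple $\ft=(P,J,J')$, where $P=P_i^\pm$ is extremal, and $J$ and $J'$ are subfamilies of $(\pi_1,\dots,\pi_r)$ and $(\sigma_1,\dots,\sigma_{r'})$, both of total rank $i$. Write $\Pi_J$ and $\Sigma_{J'}$ for the representations induced from them. The Levi subgroup $(\GL_i\times\GL_i)\times(\GL_{N+1-i}\times\GL_{N-i})$ of $P$ carries the representation
$$
I_\ft=(\Pi_J\boxtimes\Sigma_{J'})\boxtimes(\Pi_{J^c}\boxtimes\Sigma_{J'^c}).
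$$
By (D3) there is an isomorphism $I_v\cong\Ind_{P_v}^{G_v}I_{\ft,v}$, unique up to a scalar. Let $I_v^\ft\subseteq I_v$ correspond to the sections which vanish on $H_v$.

\begin{proposition}\label{prop:null}
There is a rational vector $f\in I_v^\ft$ such that $Q_{\ft,v}:=\Psi^\natural(f)\in\Qbar[X^{\pm1}]$ vanishes only at points $x$ with
\begin{equation}\label{eq:bad}
\Pi_{J,v}^\vee\cong\Sigma_{J',v}\otimes\lambda_x|\cdot|^{\pm1/2}.
\end{equation}
The sign is that of $P=P_i^\pm$. If there is no such $x$, we may take $Q_{\ft,v}=1$.
\end{proposition}

\begin{proof}
The space $I_v^\ft$ is $H_v$-stable, so $\Psi^\natural(I_v^\ft)$ is an ideal. Both $I_v^\ft$ and $\Psi^\natural$ are defined over $\Qbar$. Hence the ideal has a generator over $\Qbar$, and any such generator is the image of a rational vector.

Let $x$ be a zero of the ideal. Then $f\mapsto\Psi^\natural(f)(x)$ is a non-zero $H_v$-invariant functional on $I_v\otimes\lambda_x(\det)$ which kills $I_v^\ft$. The group $P\cap H$ is parabolic in $H$, so $P_v\backslash P_vH_v$ is closed in $P_v\backslash G_v$. Restriction of sections therefore identifies $I_v/I_v^\ft$ with the unnormalized induction of $I_{\ft,v}\otimes\delta_P^{1/2}$ from $(P\cap H)_v$ to $H_v$. By Frobenius reciprocity there is a non-zero $(P\cap H)_v$-invariant functional on
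$$
I_{\ft,v}\otimes\delta_P^{1/2}\delta_{P\cap H}^{-1}\lambda_x(\det).
$$
On the diagonal $\GL_i(k_v)$ we have $\delta_P^{1/2}\delta_{P\cap H}^{-1}=|\det|^{\pm1/2}$. Since $\Pi_{J,v}$ and $\Sigma_{J',v}$ are irreducible, \eqref{eq:bad} follows.
\end{proof}

\section{A global Birch lemma}

Our numbering places the inducing datum of $I$ in the closed positive chamber. The normalized intertwining operators are holomorphic there \cite[I.10]{MW89}. So are the normalizing factors, which up to $\varepsilon$-factors are products of quotients
$$
L(s,\pi_i\times\pi_j^\vee)/L(1+s,\pi_i\times\pi_j^\vee),\qquad i<j,
$$
at $s=0$, and of their analogues for $\Sigma$. Indeed the numerators are entire by (D2), and the denominators are non-zero by \cite{JS,Sha}. Hence the Eisenstein series is holomorphic at our point \cite[IV.1.9]{MW95}. It gives an equivariant map $E$ from $I$ to the automorphic forms on $G(\Adeles)$.

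From now on all vectors are spherical outside $S\cup\{v\mid\infty\}$. By Shahidi's formula \cite{Sha}, the Whittaker coefficient of $E(\otimes f_v)$ is $\prod_vW_{f_v}$ times a constant. This constant is non-zero, since the partial $L$-functions $L^S(s,\pi_i\times\pi_j^\vee)$ and $L^S(s,\sigma_i\times\sigma_j^\vee)$ with $i<j$ have no pole at $s=1$.

Suppose that we are given distinct places $v(\ft)\in S$, not above $p$, one for each face type. Let $T$ be the set of these places, and put
$$
Q(\chi)=\prod_\ft Q_{\ft,v(\ft)}(\chi(\varpi_{v(\ft)})).
$$
Define $f'=\otimes f_v$, over the finite places outside $S_p$, as follows. At $v(\ft)$ take the vector of Proposition \ref{prop:null}. At the other $v\in S\setminus S_p$ take a rational vector with $\Psi^\natural(f_v)=1$. Outside $S$ take the spherical vector.

\begin{theorem}[global Birch lemma]\label{thm:global}
If $f\in I$ has the factor $f'$, then $E(f)$ is null. For large $e$ and $\chi\in\widehat\Theta$ trivial on $\det K_e'$,
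$$
\int_{H(\QQ)\backslash H(\Adeles)}E(f_\infty\otimes f_e\otimes f')(h)\,\chi(\det h)\,dh
=c\cdot\vol(K_e')\,Q(\chi)\,\LL(\chi;\Pi,\Sigma),
$$
where $c\neq0$ is independent of $e$, $\chi$ and the places $v(\ft)$.
\end{theorem}

\begin{proof}
Let $P$ be extremal. By \cite[II.1.7]{MW95}, $E(f)_P(g)$ is a sum over the face types $\ft=(P,J,J')$. The term of $\ft$ is obtained by applying an intertwining operator $M_\ft:I\to\Ind_P^GI_\ft$, evaluating at $g$, and forming the Eisenstein series on the Levi subgroup. Each term is holomorphic at our point, by the argument above. At $v=v(\ft)$ Schur's lemma shows that $M_\ft$ has the isomorphism $I_v\cong\Ind I_{\ft,v}$ as a tensor factor. Hence $(M_\ft f)(g)=0$ for $g_v\in P_vH_v$. So $E(f)$ is null.

By Proposition \ref{prop:symbol}(ii) the left side of
\begin{equation}\label{eq:unfold}
\int_{H(\QQ)\backslash H(\Adeles)}E(f)(h)\chi(\det h)|\det h|^{s-\frac12}dh=c'\prod_v\Psi(s,f_v,\chi_v)
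\end{equation}
is entire. We prove \eqref{eq:unfold} for ${\rm Re}(s)\gg0$, with $c'\neq0$ coming from the Whittaker coefficient.

Fix $\pp\in S_p$. Suppose first that the $\Pi_\pp$-component of $f$ lies in the bottom step of the Bernstein-Zelevinsky filtration \cite{BZ}. This subspace is compactly induced from $\psi$ to the mirabolic subgroup. Its coinvariants vanish for the unipotent radical of every proper standard parabolic subgroup. So the Eisenstein series on $\GL_{N+1}$ is cuspidal on the mirabolic subgroup, and it has the usual Whittaker expansion there. The integral then unfolds as for cusp forms. Absolute convergence for ${\rm Re}(s)\gg0$ uses only the gauge estimates for Whittaker functions and the moderate growth of the form on $\GL_N$.

In general, both sides of \eqref{eq:unfold} are functionals of $f_\pp\in I_\pp$ with the same equivariance under $H_\pp$. For generic $s$ such functionals are multiples of $\Psi(s,\cdot,\chi_\pp)$ by \cite[(2.11)]{JPSS}. This functional is non-zero on the vectors just treated. So \eqref{eq:unfold} holds for all $f_\pp$.

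Now continue to $s=\half$ and insert (A2), Proposition \ref{prop:local} and the choice of $f'$.
\end{proof}

\section{Algebraicity and boundedness for interlacing data}\label{sec:bounded}

All levels are now maximal outside $S$. Let $\mm$ be the maximal ideal attached to $I$ in the spherical Hecke algebra outside $S$. A subscript $\mm$ denotes the generalized eigenspace.

\begin{lemma}\label{lem:coh}\leavevmode
\begin{itemize}
\item[(i)] The map $H^d(\XB_K,Z;V)_\mm\to H^d(\XX_K,V)_\mm$ is injective.
\item[(ii)] $E$ induces an isomorphism $H^d(\lieg,C;I_\infty\otimes V)\otimes I_S^{K_S}\cong H^d(\XX_K,V)_\mm$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $R$ be a parabolic subgroup of $G$, possibly $G$ itself, with Levi subgroup $M$ and unipotent radical $U_R$. Let $\mathcal A_R$ be the space of $K$-invariant automorphic forms on $U_R(\Adeles)M(\QQ)\backslash G(\Adeles)$ on which $A_G$ acts as it does on $I$. The union $\XB_R$ of the closed faces of type $R$ is homotopy equivalent to $R(\QQ)\backslash G(\Adeles)/CK$. By Franke's theorem for $M$ \cite[Theorem 18]{Fra}, together with the theorems of van Est and Kostant, its cohomology is $H^\bullet(\lieg,C;\mathcal A_R\otimes V)$.

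By \cite[II, Theorem 4.4]{JS}, the cuspidal data contributing to $\mathcal A_{R,\mm}$ are permutations of ours. As $I_\infty$ is irreducible, $\mathcal A_{R,\mm}$ is a union of $(\lieg,K_\infty)$-modules of finite length, all of whose composition factors are $I_\infty$. On such modules (A1) shows that $H^q(\lieg,C;-\otimes V)$ vanishes for $q<d$ and is left exact for $q=d$.

Each intersection of sets $Z_P$ is open and closed in some $\XB_R$, and it is stable under the Hecke correspondences outside $S$. So the $\mm$-part of its cohomology vanishes below degree $d$. The Mayer-Vietoris spectral sequence gives $H^{d-1}(Z,V)_\mm=0$. This proves (i).

By \cite[\S1.3, Theorem 1.4]{FS}, $\mathcal A_{G,\mm}$ is spanned by the Taylor coefficients of our Eisenstein series in its spectral parameter. By (D2), one cuspidal component of the constant term returns the inducing section. Hence $\mathcal A_{G,\mm}\cong I^K\otimes\mathcal D$ as a vector space, where $\mathcal D$ is the space of derivatives at our point of the parameter space. The center of $U(\lieg)$ acts on $\mathcal D$ through the germ of the infinitesimal character. Let $\mathcal J$ be the annihilator of $V^\vee$ in this center. The infinitesimal character is regular, so the germs coming from $\mathcal J$ generate the maximal ideal at our point. Therefore the subspace of $\mathcal A_{G,\mm}$ killed by $\mathcal J$ is $E(I^K)\cong I^K$. By Wigner's lemma $\mathcal J$ acts by zero on cohomology. Left exactness now gives (ii).
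\end{proof}

The boundedness argument in the next proof is that of \cite{KMS,Jan11,Jan24}, carried out in relative cohomology.

\begin{theorem}\label{thm:interlacing}
There is $\Omega\in\CC^\times$ with the following property. For every choice of the places $v(\ft)$ there is a measure $\mu$ on $\Theta$, with values in a number field, such that
$$
\Omega\int_\Theta\chi\,d\mu=Q(\chi)\,\LL(\chi;\Pi,\Sigma)\qquad\text{for all }\chi\in\widehat\Theta.
$$
\end{theorem}

\begin{proof}
For $f\in I_S$ let $\omega(f)$ be the closed form $E(\eta_\infty\otimes f)$. By (A1) and Lemma \ref{lem:coh}(ii), taking its class identifies $I_S$ with an eigenspace of $K_\infty/K_\infty^0$ in $\varinjlim H^d(\XX_K,V)_\mm$. This eigenspace is defined over $\Qbar$ in Betti cohomology. Two $\Qbar$-structures on the irreducible representation $I_S$ are proportional. After scaling $\eta_\infty$, rational vectors therefore give $\Qbar$-rational classes. This scaling does not depend on the $v(\ft)$.

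Fix a level outside $S_p$ which fixes $f'$ and is integral above $p$. We indicate only the level at $S_p$. For $f\in\mathcal I$, Theorem \ref{thm:global} and Proposition \ref{prop:symbol} give a class
$$
\xi(f)=[\omega(f\otimes f')]\in H^d(\XB_K,Z;V)_\mm,
$$
and $\xi$ commutes with translations by $G_{S_p}$. By Lemma \ref{lem:coh}(i) the class $\xi(\varphi)$ is $\Qbar$-rational. Choose a number field $F$ over which $V$, $\kappa$, $\xi(\varphi)$ and $\theta(t_p)$ are defined. Then all $\xi(f_e)$ are $F$-rational.

Through $\CC\cong\CC_p$ the group $G(\QQ_p)$ acts on $V$. Let $L\subseteq V$ be an $\OO_{\CC_p}$-lattice stable under the level. The sections whose value at $g$ lies in $g_pL$ form a local system. Let $\mathcal H(K,L)$ be the image of its relative cohomology in $H^d(\XB_K,Z;V)$. Translation by $g\in G_{S_p}$ carries $\mathcal H(K,L)$ to $\mathcal H(gKg^{-1},gL)$.

Choose $L$ stable under $G(\ZZ_p)$ and equal to the sum of its weight spaces. Scale it so that $\xi(\varphi)\in\mathcal H(K_0,L)$. Every weight of $V$ is $-\lambda$ plus a sum of positive roots, so \eqref{eq:unit} gives $\theta(t_p)^{-1}t_pL\subseteq L$. Translate $\xi(\varphi)$ by $t_p^e$, restrict to level $K_e$, and translate by $z^{-1}$. We obtain
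$$
\xi(f_e)\in\mathcal H(z^{-1}K_ez,L)\qquad\text{for all }e.
$$
Moreover $\kappa(hL)=\kappa(L)$ for $h\in H(\QQ_p)$. So for each component $\mathcal C$ of $\YY_{K_e'}$,
$$
\mu_e(\mathcal C):=\langle\kappa j^*\xi(f_e),[\mathcal C]\rangle\in F\cap\kappa(L).
$$

The determinant sends $\mathcal C$ to a point of the finite group $\Theta_e=\Theta/\det K'_e$. Divide the formula of Theorem \ref{thm:global} by the volume of the level and use Proposition \ref{prop:symbol}(iii). For large $e$ and all characters $\chi$ of $\Theta_e$ we get
$$
\Omega\sum_{\mathcal C}\chi(\det\mathcal C)\,\mu_e(\mathcal C)=Q(\chi)\,\LL(\chi;\Pi,\Sigma).
$$
Here $\Omega\neq0$ is independent of $e$ and $\chi$. It depends on the $v(\ft)$ only through a rational volume, which we absorb into $\mu_e$. By Fourier inversion the images of the $\mu_e$ on the $\Theta_e$ are compatible. They define a distribution with values in the bounded set $F\cap\kappa(L)$, up to that rational factor.
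\end{proof}

\begin{remark}
If $\Pi$ is cuspidal, there are no face types and $Q=1$. If $\Sigma$ is cuspidal as well, we recover the known measure on $\GL_{N+1}\times\GL_N$.
\end{remark}

\section{Factorization of measures}

\begin{theorem}\label{thm:factor}
Let $A,B:\widehat\Theta\to\CC$ be functions, with $B$ nowhere zero. Suppose that $\chi\mapsto A(\chi)B(\chi\eta)$ is interpolable for every $\eta\in\widehat\Theta$. Then $A$ is interpolable.
\end{theorem}

\begin{proof}
We may assume $A\ne0$. There is a unique $\CC$-valued distribution $\mu_A$ with $\int\chi\,d\mu_A=A(\chi)$. We must show that the values of $A$ lie on one $\Qbar$-line and that $\mu_A$ is bounded.

Suppose that $A(\chi)$ and $A(\chi\zeta)$ are non-zero, and let $l$ be the order of $\zeta$. The hypothesis for $\eta=\zeta^i$ gives
$$
\frac{A(\chi\zeta)\,B(\chi\zeta^{i+1})}{A(\chi)\,B(\chi\zeta^i)}\in\Qbar.
$$
The product over $i$ modulo $l$ is $(A(\chi\zeta)/A(\chi))^l$. So $A(\chi\zeta)/A(\chi)$ is algebraic.

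Boundedness may be checked for each character of $\Delta$ separately. We therefore assume $\Theta=\ZZ_p^\delta$ with $\delta\ge1$. Then $\widehat\Theta$ is the group of points $z=(z_1,\dots,z_\delta)$ whose coordinates are $p$-power roots of unity. Measures correspond to bounded analytic functions on the polydisc $|z_i-1|_p<1$, and such a function is determined by its values on $\widehat\Theta$. By hypothesis there are bounded analytic functions $F_\eta$ with
$$
F_\eta(z)=A(z)B(z\eta)\qquad(z,\eta\in\widehat\Theta).
$$
Comparing values on $\widehat\Theta$, we obtain for $\zeta,\eta,\eta'\in\widehat\Theta$ the identity of analytic functions
\begin{equation}\label{eq:prop}
F_{\eta\zeta^{-1}}(z\zeta)\,F_{\eta'}(z)=F_{\eta'\zeta^{-1}}(z\zeta)\,F_\eta(z).
\end{equation}

Let $\Xi$ be the $p^e$-torsion of $\widehat\Theta$, with $e$ so large that $A|_\Xi\neq0$. Take $\rho\in p^\QQ$ with $\rho<1$ and close to $1$. Let $R$ be the Tate algebra over $\CC_p$ of the closed polydisc $|z_i-1|_p\le\rho$, with its multiplicative supremum norm $\|\cdot\|_\rho$. The group $\Xi$ acts on $R$ by translation. Let $R_0\subseteq R$ be the Tate algebra of radius $\rho^{p^e}$ in the variables $z_i^{p^e}-1$. By Weierstrass division,
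$$
R=\bigoplus_{0\le a_i<p^e}z^aR_0.
$$
The $z^a$ are units, and these summands are the eigenspaces of $\Xi$. Both $R$ and $R_0$ are noetherian and factorial \cite[5.2.6]{BGR}.

Let $\Xi$ act semilinearly on the free module $\bigoplus_{\eta\in\Xi}R$ by
$$
(\zeta\mathbf g)_\eta(z)=g_{\eta\zeta^{-1}}(z\zeta).
$$
The invariant vectors are those of the form $(g(z\eta))_\eta$ with $g\in R$. Let $M$ be the submodule of vectors proportional to $\mathbf F=(F_\eta)_{\eta\in\Xi}\neq0$ over the fraction field of $R$. It is free of rank one because $R$ is factorial, and it is $\Xi$-stable by \eqref{eq:prop}. Its eigenspace decomposition is $M=\bigoplus z^aM^\Xi$. Thus $M^\Xi$ is a projective $R_0$-module of rank one. It is free because $R_0$ is factorial. So $M$ has an invariant generator, and there are $f,g\in R$ with
$$
F_\eta(z)=f(z)\,g(z\eta)\qquad\text{for all }\eta\in\Xi.
$$
In particular $A(z)B(z')=f(z)g(z')$ for $z,z'\in\Xi$. After scaling $f$ and $g$ by inverse constants we have $f=A$ and $g=B$ on $\Xi$. Consequently
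$$
\|f\|_\rho=\frac{\|F_1\|_\rho}{\|g\|_\rho}\le\frac{\sup|F_1|_p}{|B(1)|_p}=:c,
$$
and $c$ depends neither on $e$ nor on $\rho$.

The remainder of $f$ on division by the $z_i^{p^e}-1$ has degree less than $p^e$ in each variable and agrees with $A$ on $\Xi$. So it is the polynomial
$$
\sum_{0\le a_i<p^e}\mu_A(a+p^e\ZZ_p^\delta)\,z^a,
$$
which does not depend on $\rho$. Weierstrass division bounds its $\rho$-norm by $c$. Letting $\rho\to1$, we find $|\mu_A(a+p^e\ZZ_p^\delta)|_p\le c$ for all $a$ and all large $e$.
\end{proof}

\section{The measure for $\GL_m\times\GL_n$}

\begin{theorem}\label{thm:main}
Let $k$ be a number field and $m,n\ge1$. Let $\pi$ and $\sigma$ be cohomological cuspidal representations of $\GL_m(\Adeles_k)$ and $\GL_n(\Adeles_k)$, ordinary at $S_p$. Assume that $(\pi,\sigma)$ is critical and satisfies {\rm(H1)--(H3)}. If $m=n$, assume that $S_p$ contains all places above $p$.

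Then there are $\Omega\in\CC^\times$ and a $p$-adically bounded $\Qbar$-valued measure $\mu$ on $\Theta$ such that
$$
\Omega\cdot\int_\Theta\chi\,d\mu=\LL(\chi;\pi,\sigma)
$$
for every character $\chi$ of $\Theta$ of finite order, with $\LL$ as in \eqref{eq:L}.
\end{theorem}

We keep these hypotheses throughout the section. Replacing $(\pi,\sigma)$ by $(\pi\otimes|\cdot|^y,\sigma\otimes|\cdot|^{-y})$ with $y\in\half\ZZ$ changes neither the words nor $\LL$, and we do so freely.

\begin{lemma}\label{lem:complete}
There are an integer $N$ and cohomological cuspidal representations $\tau_i,\tau_j'$ of ranks at most $2$, ordinary at $S_p$, such that the families $(\pi,\tau_1,\tau_2,\dots)$ and $(\sigma,\tau_1',\tau_2',\dots)$ satisfy {\rm(D1)}. Moreover $w(\pi')+w(\sigma')\neq0$ for every pair $(\pi',\sigma')\ne(\pi,\sigma)$ taken from the two families.
\end{lemma}

\begin{proof}
We first complete the words. Given one of our words $W$, insert a new $\lB$ between any two adjacent letters $\lA$, and a new $\lA$ between any two adjacent letters $\lB$. Call these new letters \emph{inner}. The resulting word $W'$ alternates. Add \emph{outer} letters at both ends to reach the word $\lA\lB\cdots\lB\lA$ of length $2N+1$. Denote it, with the old letters marked, by $\widetilde W$.

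For a suitable large $N$ we can arrange that $W\mapsto\widetilde W$ commutes with reversal. If $W$ is not a palindrome, we make the choice for one of $W$ and its reverse. A palindrome has to be extended symmetrically. This is possible for even $N$ if the middle letter of $W'$ is $\lA$, and for odd $N$ otherwise. By (H3) this is a single parity condition on $N$. Normalize $\pi$ to have exponents in $\frac N2+\ZZ$.

Next we give values to the new letters, in $\frac N2+\ZZ$ for $\lA$ and in $\frac{N+1}2+\ZZ$ for $\lB$, so that the values decrease along each $\widetilde W_\iota$. Here $\iota$ runs through the embeddings of $k_1$. Reversal matches each new letter at $\iota$ with a \emph{partner} at $\bar\iota$. Put $w=w(\pi)$ and $w'=w(\sigma^\vee)$, and choose $\epsilon=\pm1$ with $\epsilon(w-w')\ge0$. For distinct partners we require that the two values have the sum $w'-\epsilon$ if the letters are $\lA$, and $w+\epsilon$ if they are $\lB$.

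Consider an inner $\lA$ lying between the exponents $c'<c$ of $\sigma^\vee$. Its partner lies between $w'-c$ and $w'-c'$. A value $x$ is admissible exactly when $x$ and $x+\epsilon$ both lie in $(c',c)$. Such an $x$ exists by (H2). Inner letters $\lB$ are treated in the same way. To the $l$-th outer letter to the left of $W'$ we give the admissible value in $[lD,lD+1)$, where $D$ is large. Its partner then has a value within a bounded distance of $-lD$.

A new letter is its own partner only if $k_1$ is totally real and the letter is the middle one. It is then inner, and this happens for all $\iota$ at once. If it is an $\lA$, its interval $(c',c)$ has center $w'/2$. We give it whichever of the values $(w'-\epsilon)/2$ and $(w'-2\epsilon)/2$ lies in $\frac N2+\ZZ$. In the second case $c-c'$ is odd, hence at least $3$. So the value lies in the interval in both cases. For a $\lB$ we use $(w+\epsilon)/2$ or $(w+2\epsilon)/2$.

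Let $x_{\iota,1}>\dots>x_{\iota,h}$ be the values of the new letters $\lA$, where $h=N+1-m$. Choose an imaginary quadratic field $F_0\not\subseteq k$ in which $p$ splits, with embeddings $\varsigma,\bar\varsigma$. For $i\le h/2$ assign $x_{\iota,i}$ to $(\iota,\varsigma)$ and $x_{\iota,h+1-i}$ to $(\iota,\bar\varsigma)$. This function on the embeddings of the CM field $k_1F_0$ has a constant sum on conjugate pairs. By Weil's criterion it is the list of exponents of a Hecke character. Compose that character with the norm from $kF_0$, and let $\tau_i$ be its automorphic induction to $k$.

The exponents of $\tau_i$ are $x_{\iota,i}>x_{\iota,h+1-i}$, so it is cuspidal and cohomological. Each $\pp\in S_p$ splits in $kF_0$, and the two places above it are distinguished by $\varsigma$ and $\bar\varsigma$. Hence $\tau_i$ is ordinary. If $h$ is odd, we add a Hecke character of $k$ with the exponents $x_{\iota,(h+1)/2}$. The $\tau_j'^\vee$ are built from the new letters $\lB$ in the same way.

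The word $\widetilde W_\iota$ depends only on $W_\iota$ and is reversed by conjugation. This gives (D1). Finally $w(\tau_i)\in\{w'-\epsilon,w'-2\epsilon\}$ and $w(\tau_j'^\vee)\in\{w+\epsilon,w+2\epsilon\}$. The last assertion follows from $\epsilon(w-w')\ge0$.
\end{proof}

Call a face type \emph{principal} if $(J,J')=(\{\pi\},\{\sigma\})$. There are none if $m\neq n$. If $m=n$ there are two, one for each sign.

\begin{lemma}\label{lem:twist}
Let $T_0$ be a finite set of finite places. After twisting the $\tau_i$ and $\tau_j'$ by characters of finite order, we can choose $S\supseteq T_0$ such that the following holds for all $\eta,\eta'\in\widehat\Theta$.
\begin{itemize}
\item[(i)] The families $(\pi,\tau_1\otimes\eta,\tau_2\otimes\eta,\dots)$ and $(\sigma,\tau_1'\otimes\eta',\tau_2'\otimes\eta',\dots)$ form, with $S$, an interlacing datum.
\item[(ii)] There are distinct places $v(\ft)\in S\setminus T_0$, not above $p$, one for each non-principal face type, with $Q_{\ft,v(\ft)}=1$.
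\item[(iii)] For every pair $(\pi',\sigma')\neq(\pi,\sigma)$ from these families, $\LL(\,\cdot\,;\pi',\sigma')$ is nowhere zero.
\end{itemize}
\end{lemma}

\begin{proof}
Let $S_0$ consist of $T_0$, the places above $p$ and the places where one of the representations ramifies. For $v\in S_0$ consider the supercuspidal supports at $v$ of $\pi$, $\sigma^\vee$, the $\tau_i$ and the $\tau_j'^\vee$. Let $\mathcal E_v$ be the finite set of characters $\omega$ such that $\varrho'\cong\varrho\otimes\omega|\cdot|^y$ for some $\varrho,\varrho'$ in these supports and some $y\in\{\pm\half,\pm1\}$.

Take an odd prime $\ell$ larger than the number of representations. We require that it divides neither $p\cdot\#\Delta$ nor the order of any element of finite order of an $\mathcal E_v$. By the Grunwald-Wang theorem there is a Hecke character $\vartheta$ of order $\ell$ which is non-trivial at each $v\in S_0$ and ramifies at more places outside $S_0$ than there are face types. Let $S$ be the union of $S_0$ and its ramified places. Twist the $\tau_i$ and the $\tau_j'^\vee$ by pairwise distinct non-trivial powers of $\vartheta$.

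At $v\in S\setminus S_0$ inertia acts on the parameter of each of $\pi,\sigma^\vee,\tau_i,\tau_j'^\vee$ by a scalar character. These characters are distinct, except that those of $\pi$ and $\sigma^\vee$ agree. This gives (D2), and (D3) at $v$. It also excludes \eqref{eq:bad} for non-principal face types, which proves (ii).

Let $v\in S_0$. For $\chi\in\widehat\Theta$ and $\ell\nmid a$ the character $\vartheta_v^a\chi_v$ has order divisible by $\ell$, so it is not in $\mathcal E_v$. Hence no segments of two distinct members of a family are linked, and (D3) holds by \cite[Theorem 9.7]{Zel}. This proves (i).

For the same reason, no product of inducing characters of $\pi'_\pp\otimes\chi_\pp$ and $\sigma'_\pp$ equals $|\cdot|^{\pm1/2}$. So the $\gamma$-factors and the omitted $L$-factors in $\LL(\chi;\pi',\sigma')$ are finite and non-zero. In the unitary normalization the $L$-function is evaluated at $(1+w(\pi')+w(\sigma'))/2$, which lies outside $(0,1)$. The completed $L$-function does not vanish there, by \cite{JS,Sha} and the functional equation. This proves (iii).
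\end{proof}

Suppose that $m=n$, and fix a sign. Call a continuous character $x:\Theta\to\CC_p^\times$ \emph{bad} at $v$ if
$$
\pi_v^\vee\cong\sigma_v\otimes\lambda_{x(\varpi_v)}|\cdot|^{\pm1/2}.
$$

\begin{lemma}\label{lem:equal}
Outside any given finite set of places there is a finite set $T^\pm$ of unramified finite places, not above $p$, with the following property. The set of characters which are bad at all $v\in T^\pm$ is finite, contains no character of finite order, and is empty if $\delta=1$.
\end{lemma}

\begin{proof}
Start with finitely many places whose uniformizers generate $\Theta$ topologically. If $x$ is bad at $v$, the central characters determine $x(\varpi_v)^m$. So only finitely many $x$ remain. We can remove any of them by adding a place, unless it is bad at almost all places. Let $x$ be of the latter kind. By \eqref{eq:notdual} and strong multiplicity one, $x$ is not the product of a character of finite order and an integral power of the cyclotomic character. It remains to exclude $\delta=1$.

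As $S_p$ contains all places above $p$, the equality $\delta=1$ forces $k$ to be totally real. Normalize $\pi$ to have integral exponents. Then the characteristic polynomials of the Satake parameters of $\pi^\vee$ and $\sigma\otimes|\cdot|^{\pm1/2}$ have coefficients in a number field $F$ \cite{Clo}. Comparing determinants, we get $x(\varpi_v)^m=\omega(\varpi_v)q_v^y$ for almost all $v$, with $y\in\ZZ$ and $\omega$ of finite order. Comparing traces, we get $x(\varpi_v)\in F$ whenever the trace for $\pi_v^\vee$ is non-zero.

That trace is non-zero on a set of positive density, by Chebotarev's theorem for the Galois representation of $\pi^\vee$ \cite{HLTT}. Choose such a $v$ of degree one, above a prime unramified in $F$. Taking valuations at that prime gives $m\mid y$. So $x$ differs from an integral power of the cyclotomic character by a character of finite order, a contradiction.
\end{proof}

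\begin{proof}[Proof of Theorem \ref{thm:main}]
If $m\ne n$, put $T_0=\emptyset$. If $m=n$, choose disjoint sets $T^+$ and $T^-$ as in Lemma \ref{lem:equal}, and let $T_0$ be their union. Apply Lemmas \ref{lem:complete} and \ref{lem:twist}, and put
\begin{align*}
A_{11}&=\LL(\,\cdot\,;\pi,\sigma),&A_{12}&=\prod_j\LL(\,\cdot\,;\pi,\tau_j'),\\
A_{21}&=\prod_i\LL(\,\cdot\,;\tau_i,\sigma),&A_{22}&=\prod_{i,j}\LL(\,\cdot\,;\tau_i,\tau_j').
\end{align*}
The last three functions are nowhere zero. For the datum of Lemma \ref{lem:twist}(i) we have
\begin{equation}\label{eq:four}
\LL(\chi;\Pi,\Sigma)=A_{11}(\chi)\,A_{21}(\chi\eta)\cdot A_{12}(\chi\eta')\,A_{22}(\chi\eta\eta').
\end{equation}
We claim that this function of $\chi$ is interpolable for all $\eta$ and $\eta'$. For $m\neq n$ this is Theorem \ref{thm:interlacing} with $Q=1$.

Let $m=n$, and let $\ft^\pm$ be the two principal face types. Assign to them any places $v^\pm\in T^\pm$. Then $Q(\chi)$ is the value at $\chi$ of
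$$
Q_{\ft^+,v^+}([\varpi_{v^+}])\cdot Q_{\ft^-,v^-}([\varpi_{v^-}])\in\Qbar[\Theta].
$$
These finitely many elements, and the corresponding measures of Theorem \ref{thm:interlacing}, lie in $\Lambda=\OO_F[[\Theta]][1/p]$ for some finite extension $F/\QQ_p$. Let $\mathfrak a\subseteq\Lambda$ be the ideal generated by these elements. For each $a\in\mathfrak a$ there is then a unique $\mu_a\in\Lambda$ with
$$
\Omega\,\mu_a(\chi)=a(\chi)\,\LL(\chi;\Pi,\Sigma)\qquad(\chi\in\widehat\Theta),
$$
and $a\mapsto\mu_a$ is $\Lambda$-linear.

The ring $\Lambda$ is regular, and its maximal ideals have height $\delta\ge1$. By Proposition \ref{prop:null} and Lemma \ref{lem:equal}, $\mathfrak a$ is the unit ideal or has height at least $2$. Hence $\mu_a=a\mu$ for a single $\mu\in\Lambda$. By Lemma \ref{lem:equal} again, at each $\chi\in\widehat\Theta$ one of the generators of $\mathfrak a$ is non-zero. So $\Omega\,\mu(\chi)=\LL(\chi;\Pi,\Sigma)$, and $\mu(\chi)$ is algebraic. This proves the claim.

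Fix $\eta$ and let $\eta'$ vary in \eqref{eq:four}. Theorem \ref{thm:factor}, with $B(\chi)=A_{12}(\chi)A_{22}(\chi\eta)$, shows that $\chi\mapsto A_{11}(\chi)A_{21}(\chi\eta)$ is interpolable. This holds for every $\eta$. A second application, with $B=A_{21}$, shows that $A_{11}$ is interpolable.
\end{proof}

\section{Tensor products of symmetric powers}

Let $k=\QQ$, so that $\Theta=\ZZ_p^\times/\{\pm1\}$. Conditions (H1) and (H3) are empty. A highest weight is regular exactly when consecutive exponents differ by at least $2$. Theorem \ref{thm:main} therefore gives the following.

\begin{corollary}\label{cor:Q}
Let $\pi$ and $\sigma$ be cohomological cuspidal representations of $\GL_m(\Adeles)$ and $\GL_n(\Adeles)$ with regular highest weights, ordinary at $p$, and let $mn$ be even. Then for every critical point $s_0$ of $L(s,\pi\times\sigma)$ and every Dirichlet character $\omega$, the function
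$$
\chi\mapsto\LL(\chi;\pi,\sigma\otimes\omega|\cdot|^{s_0-\frac12})
$$
is interpolated by a bounded $\Qbar$-valued measure on $\ZZ_p^\times/\{\pm1\}$, up to a period.
\end{corollary}

Now let $f$ and $g$ be newforms without complex multiplication, of levels prime to $p$ and ordinary at $p$. By Newton and Thorne \cite{NT} all their symmetric powers are cuspidal automorphic representations. They are cohomological and ordinary at $p$. Consecutive exponents of $\Sym^af$ differ by the weight of $f$ minus one.

\begin{corollary}
Suppose that $f$ and $g$ have weights at least $3$ and that $a,b\ge0$ are not both even. Then the conclusion of Corollary \ref{cor:Q} holds at every critical point of $L(s,\Sym^af\otimes\Sym^bg)$.
\end{corollary}

Since (H2) concerns only adjacent equal letters, weight two is not always excluded. Let $g$ belong to an elliptic curve with good ordinary reduction at $p$, let $f$ have weight at least $3$, and let $a$ be even. At the central point the word of $(\Sym^af,g)$ is
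$$
\lA\cdots\lA\,\lB\lA\lB\,\lA\cdots\lA,
$$
so (H2) holds. The center is the only critical point of $L(s,\Sym^af\otimes g)$, and Theorem \ref{thm:main} interpolates its twisted central values for every even $a$.

\end{document}
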